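\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Scattering and blow-up for generic supercritical gKdV]{Scattering and blow-up below the ground state for the mass-supercritical generalized KdV equation with a generic nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ground state dichotomy for the generalized KdV equation with nonlinearity $u^p(1+\lambda\theta(u))$, where $p\ge6$ is any integer, $\theta$ is a generic Schwartz function and $\lambda\neq0$ is small. Below the ground state, solutions inside the potential well scatter, and all others blow up in finite or infinite time. In particular negative energy forces blow-up, whatever the mass. We also show that a bounded solution of any size either scatters or resolves into solitary waves along a sequence of times.
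\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns large solutions of the generalized KdV equation
\begin{equation}\label{eq}
u_t+(u_{xx}+f(u))_x=0,\qquad u(0)=u_0\in H^1(\R).
\end{equation}
With $F(y)=\int_0^yf$, the flow conserves the mass and the energy,
\[
M(u)=\int u^2\,dx,\qquad E(u)=\int \tfrac12u_x^2-F(u)\,dx,
\]
and hence the action $A_c=E+\frac c2M$. A \emph{solitary wave} is a solution $Q(x-ct)$ with $0\ne Q\in H^1$. A solution \emph{scatters} forward in time if $e^{t\partial_x^3}u(t)$ converges in $H^1$ as $t\to\infty$.

The power $f(u)=u^p$ is mass-critical for $p=5$ and mass-supercritical for $p>5$. For the defocusing sign, scattering was proved in \cite{Do} and \cite{FLPV}, using the monotonicity formula of \cite{Ta}. For the focusing critical equation, \cite{DG} conjectured scattering below the mass of the soliton, and showed that no such solution stays near the soliton. Proofs of this conjecture have recently been given in \cite{ZLL} and \cite{A1}.

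In the supercritical case one expects the picture known for the Schr\"odinger equation \cite{KM,HR}. For $c>0$, let $H_+(c)>0$ and $H_-(c)<0$ be the extreme values of the positive and the negative solitary wave of speed $c$. Put $H_-(c)=-\infty$ if there is no negative one. Let $d(c)$ be the least action $A_c$ of these waves.

\begin{conjecture}\label{conj}
Suppose that $A_c(u_0)<d(c)$ for some $c>0$.
\begin{enumerate}
\item If $H_-(c)<u_0<H_+(c)$ everywhere, then $u$ is global and scatters in both time directions.
\item Otherwise $\|u_x(t)\|_{L^2}$ is unbounded in both time directions on the maximal interval of existence.
\end{enumerate}
\end{conjecture}

For $f(u)=u^p$ the hypothesis is the usual condition $E(u_0)M(u_0)^\sigma<E(Q)M(Q)^\sigma$, with $\sigma=\frac{p+3}{p-5}$. Global existence in case (1) is proved in \cite{FLP}, and \cite{A2} obtains scattering under suitable mass-energy conditions below the threshold. Case (2) contains all data of negative energy, and no analogue of Glassey's identity is known for \eqref{eq}. The blow-up theorems of \cite{Me} for $p=5$, and of \cite{Ko,La} for $p$ slightly above $5$, concern solutions close to the soliton.

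We consider the nonlinearities
\begin{equation}\label{f}
f(u)=u^p\big(1+\lambda\theta(u)\big),\qquad p\ge5\text{ an integer},\quad \lambda\in\R,\quad\theta\in\mathscr S,
\end{equation}
where $\mathscr S$ is the real Schwartz space. In Section \ref{s:rad} we construct a dense $G_\delta$ set $\mathscr G\subset\mathscr S$, which does not depend on $p$ or $\lambda$. Our main result is the following.

\begin{theorem}\label{main}
Let $\theta\in\mathscr G$ and $p\ge6$. There is $\lambda_0>0$ such that Conjecture \ref{conj} holds whenever $0<|\lambda|\le\lambda_0$. In particular, every nonzero solution with $E(u_0)\le0$ blows up in finite or infinite time.
\end{theorem}

The solitary waves show that the threshold is sharp. We derive Theorem \ref{main} from a statement with no restriction on the size of the solution.

\begin{theorem}\label{res}
Let $\theta\in\mathscr G$, $p\ge6$ and $\lambda\ne0$. Let $u$ be a solution which is bounded in $H^1$ on $[0,\infty)$ and does not scatter forward. Then there are $J\ge1$, solitary wave profiles $Q_1,\dots,Q_J$, times $t_n\to\infty$ and points $x_n^j$, with $|x_n^i-x_n^j|\to\infty$ for $i\ne j$, such that
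\[
\Big\|u(t_n)-\sum_{j=1}^JQ_j(\cdot-x_n^j)\Big\|_{L^\infty(\R)}\to0 .
\]
\end{theorem}

These results have three limitations. They do not cover $\lambda=0$, so we do not settle Conjecture \ref{conj} for the pure power. We do not show that the blow-up time is finite. The resolution is obtained only along a sequence of times.

\begin{definition}\label{ap}
A global solution $u$ is \emph{almost periodic} if it is bounded in $H^1$ and, for some function $x(t)$, the set $\{u(t,\cdot+x(t)):t\in\R\}$ is precompact in $L^2$.
\end{definition}

The proof has two parts, a reduction and a rigidity theorem.

\begin{theorem}\label{red}
Let $p\ge6$, and let $u$ be bounded in $H^1$ on $[0,\infty)$ without scattering forward. Then there are $t_n\to\infty$ and $x_n$ such that $u(t_n+\cdot,x_n+\cdot)$ converges locally uniformly to a nonzero almost periodic solution.
\end{theorem}

This is proved in Section \ref{s:red} by concentration compactness, following the ideas of \cite{KM,DKM}.

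\begin{theorem}\label{rig}
Let $\theta\in\mathscr G$, $p\ge5$ and $\lambda\neq0$. Every nonzero almost periodic solution is a solitary wave.
\end{theorem}

The model for Theorem \ref{rig} is the Liouville theorem of \cite{MM}. There the solution is close to the soliton, so it travels to the right and decays exponentially. Here nothing is assumed about size, direction of motion or rate of decay. This is essential for scattering, because a minimal counterexample could move to the left, among the radiation.

Theorem \ref{rig} is proved in three steps. In Section \ref{s:reg} we show that an almost periodic solution is smooth, and that the bounds on its tails involve high derivatives of $f$ only near zero. The argument on nested cones used there is adapted from \cite{ZLL}, and Corollary \ref{prop} is a form of the propagation of regularity in \cite{ILP}.

In Section \ref{s:rad} we add very small, very narrow bumps to $f$. When a local extremum of $u$ crosses the level of a bump, it emits a high frequency wave which the smooth tails cannot contain. So for generic $f$ the extreme values of $u$ do not change in time. The principle that generic perturbations make localized oscillations radiate is well known; see \cite{Si} and, for small Klein--Gordon breathers, \cite{GGSZ}.

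In Section \ref{s:vir} we use the value of $u$ as a coordinate between consecutive extrema. In this coordinate $f$ drops out of the virial identities, and a convexity argument identifies the solitary wave.

\section{Preliminaries}

\subsection{Notation and linear estimates}
We write $S=L^5_xL^{10}_t$, $Y=L^1_xL^2_t$ and $X=L^\infty_tL^2_x\cap S$. A norm over a time interval, or over a subset of $\R^2$, is the norm of the product with its indicator function. By \cite{KPV}, if $w_t+w_{xxx}=G_x$ on an interval $I\ni t_0$, then
\begin{equation}\label{lin}
\|w\|_{X(I)}\lesssim\|w(t_0)\|_{L^2}+\|G\|_{Y(I)} .
\end{equation}
The Hilbert transform in $x$ is bounded on $S$. Hence the norm on $X$ of a Fourier multiplier in $x$ is controlled by the supremum and the total variation of its symbol.

\subsection{Solutions to gKdV}
All our nonlinearities are smooth and vanish to order five at zero. By H\"older's inequality, for uniformly bounded $u,v$,
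\begin{equation}\label{nl}
\|f(u)-f(v)\|_Y\lesssim(\|u\|_S+\|v\|_S)^4\|u-v\|_S,\qquad \|f(u)_x\|_Y\lesssim\|u\|_S^4\|u_x\|_S .
\end{equation}
Solutions are understood to lie in $C_tH^1\cap S$ on compact time intervals. The contraction argument of \cite{KPV}, with \eqref{lin} and \eqref{nl}, gives the following standard facts.

\begin{lemma}\label{loc}
\begin{enumerate}
\item Given $R,\eta>0$ there is $\tau>0$ such that data with $\|u_0\|_{H^1}\le R$ have a unique solution on $[-\tau,\tau]$, with $\|u\|_X+\|u_x\|_X\le C_0R$ and $\|u\|_S\le\eta$. Here $C_0$ is absolute, and $\tau$ depends on $f$ only through $\|f\|_{C^5[-C_0R,C_0R]}$. Mass and energy are conserved.
\item Suppose that $\|u(t)\|_{H^1}\le R$ for all $t\geq0$. If $\|u\|_{S([0,\infty))}<\infty$, then $u$ scatters forward. If $M(u)$ is small in terms of $R$, then $\|u\|_S\lesssim M(u)^{1/2}$.
\item Solutions bounded in $L^\infty_tH^1$ are uniformly H\"older continuous in $(t,x)$, and their locally uniform limits are solutions.
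\end{enumerate}
\end{lemma}

With $\mu=u_{xx}+f(u)$ and $e=\frac12u_x^2-F(u)$, the local conservation laws are
\begin{equation}\label{cl}
(u^2)_t+(2u\mu-u_x^2-2F(u))_x=0,\qquad e_t+(u_x\mu_x-\tfrac12\mu^2)_x=0 .
\end{equation}
By the first, the mass of a bounded solution crosses a smooth cutoff of width $L\ge1$ at a rate $O(1/L)$. So a nonzero almost periodic solution has $|x(t)-x(s)|\lesssim1$ for $|t-s|\le1$. After linear interpolation between integer times, we may assume that $x(t)$ is Lipschitz.

\subsection{Solitary waves}
Let $W_c(y)=\frac c2y^2-F(y)$. A solitary wave profile solves $Q''+f(Q)=cQ$, and so $\frac12(Q')^2=W_c(Q)$. By uniqueness for this ODE, $Q$ has no zero and exactly one critical point. Its speed is positive, since $c\le0$ would give $|Q'|\lesssim|Q|^3$, which is incompatible with $Q\in L^2$. If $H$ is the extreme value of $Q$, then
\begin{equation}\label{act}
A_c(Q)=2\Big|\int_0^H\sqrt{2W_c(y)}\,dy\Big| .
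\end{equation}

\begin{lemma}\label{gs}
Let $p\ge6$, and let $|\lambda|$ be small in terms of $p$ and $\theta$. Then every solitary wave profile $Q$, of any speed, satisfies $A_c(Q)\ge d(c)>0$ for all $c>0$. Also $d(c)/c\to\infty$ as $c\to0$.
\end{lemma}

\begin{proof}
Put $q(y)=(yf-2F)/y^6$. We have $q=y^{p-5}\big(\frac{p-1}{p+1}+O(\lambda)\big)$ and
\[
y^7q'=y^2f'-7yf+12F=y^{p+1}\Big(\frac{(p-1)(p-5)}{p+1}+O(\lambda)\Big).
\]
So $q$ is positive and increasing on $(0,\infty)$, with $q(0+)=0$. Since $(F/y^2)'=y^3q$, each $c>0$ has exactly one positive profile $Q_c$ up to translation, and $H=H_+(c)$ increases with $c$. Its mass
\[
M(Q_c)=2\int_0^1 r\Big(2\int_r^1s^3q(Hs)\,ds\Big)^{-1/2}dr
\]
decreases with $c$, and tends to infinity as $c\to0$.

By \eqref{act}, $d_+(c)=A_c(Q_c)$ has derivative $M(Q_c)/2$. Thus $d_+$ is concave, $d_+(c)/c\to\infty$ as $c\to0$, and
\[
A_c(Q_{c'})=d_+(c')+(c-c')d_+'(c')\ge d_+(c).
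\]
For odd $p$ the negative waves are treated in the same way. For even $p$ there are none, because $F<0$ on $(-\infty,0)$.
\end{proof}

\section{Reduction to almost periodic solutions}\label{s:red}

In this section $p\ge6$, so $|f(y)|\lesssim|y|^6$ on bounded sets.

\begin{lemma}[Decoupling]\label{dec}
Let $I_n$ be compact intervals. Let $u_n$ be solutions with $\|u_n(t)\|_{H^1}\le R$ on neighborhoods of $I_n$ whose radii tend to infinity. Suppose that $\limsup M(u_n)\le m$ and $1\le\|u_n\|_{S(I_n)}\le B$.

Along a subsequence, there are at most countably many sequences $(t_n^j,x_n^j)\in I_n\times\R$ such that $u_n(t_n^j+\cdot,x_n^j+\cdot)$ converges to a global solution $v^j$, and $\sum_jM(v^j)\le m$. Moreover, if $I_n'\subset I_n$ are intervals and $I_n'-t_n^j$ converges to $I^j$, possibly empty, then
\begin{equation}\label{decS}
\limsup_{n\to\infty}\|u_n\|_{S(I_n')}\le C+C\sum_j\|v^j\|_{S(I^j)}^5,
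\end{equation}
with $C$ independent of $B$.
\end{lemma}

\begin{proof}
The lengths $|I_n|$ are bounded below by Lemma \ref{loc}. By H\"older continuity, a unit square around a point where $|u_n|>\ep$ carries an $S(I_n)$ norm of at least $c(\ep)$. The tenth power of the $S$ norm is superadditive over disjoint sets, so the number of disjoint squares of this kind is bounded.

A diagonal extraction therefore gives pairwise diverging centers with the following property. For each $\ep>0$ there are finitely many squares $D_n^j=(t_n^j,x_n^j)+[-\ell,\ell]^2$ outside which $|u_n|\le\ep$ on $I_n\times\R$, for large $n$. The part of $f(u_n)$ outside these squares has $Y$ norm $O(\ep B^5)$. Now \eqref{decS} follows from \eqref{lin} on letting $\ep\to0$.

It remains to bound the masses. Fix $j$ and $\ep$. Let $a_n=\min I_n$ and $s_n=\max(a_n,t_n^j-\ell)$, and assume that $s_n-t_n^j\to s$. Let $\psi_n^j$ be the free Airy wave equal to $v^j(s,\cdot-x_n^j)$ at time $s_n$. Then
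\[
M(v^j)+o(1)=\langle u_n(s_n),\psi_n^j(s_n)\rangle=\langle u_n(a_n),\psi_n^j(a_n)\rangle+\int_{a_n}^{s_n}\!\!\int f(u_n)\,\partial_x\psi_n^j .
\]
The square $D_n^j$ does not contribute to the integral. The other squares contribute $o(1)$, since their centers diverge from $(t_n^j,x_n^j)$. The rest contributes $O(\ep B^5)$ by \eqref{lin}. The waves $\psi_n^j$ are asymptotically orthogonal and have mass $M(v^j)$. We apply Bessel's inequality to any fixed finite number of them and let $\ep\to0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{red}}]
Let $\Omega$ be the set of all limits of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\infty$. It is closed under translations and locally uniform limits. Put
\[
\Lambda(m)=\sup\{\|v\|_{S(\R)}:v\in\Omega,\ M(v)\le m\}.
\]
By Lemma \ref{loc}, $\Lambda(m)$ is finite for small $m$. Whenever it is finite,
\begin{equation}\label{sm}
\|v\|_{S(\R)}^5\le C(m)M(v)\qquad\text{for }v\in\Omega,\ M(v)\le m .
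\end{equation}
Since $u$ does not scatter, for each $B\ge1$ there are intervals $I_n$ tending to infinity with $\|u\|_{S(I_n)}=B$. If $\Lambda(M(u))$ were finite, \eqref{decS} and \eqref{sm} would bound $B$. Hence $m_*=\inf\{m:\Lambda(m)=\infty\}$ is positive and finite.

Consider any sequence $v_n\in\Omega$ such that
\begin{equation}\label{ps}
\limsup M(v_n)\le m_*,\qquad\|v_n\|_{S((-\infty,0])}\to\infty,\qquad \|v_n\|_{S([0,\infty))}\to\infty .
\end{equation}
Such sequences exist by the definition of $m_*$ and translation in time. Fix $m\in(m_*/2,m_*)$. Choose intervals $I_n^\pm$ adjacent to $0$, one on each side, with $\|v_n\|_{S(I_n^\pm)}=B$, and apply Lemma \ref{dec} on their union.

The profiles of mass at most $m$ contribute at most $C(m)$ to \eqref{decS}, and at most one profile has larger mass. For large $B$ this profile must exist, and it must have large $S$ norm on the limits of both $I_n^+-t_n^j$ and $I_n^--t_n^j$. Neither limit is then empty, so $t_n^j$ is bounded and may be taken to be $0$. Thus $v_n(\cdot,\cdot+x_n)\to v\in\Omega$ with $M(v)>m$.

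Repeat this with $m\uparrow m_*$ and $B\to\infty$. The large profile is always a translate of $v$, because two diverging locations cannot each hold more than half of the mass. So $M(v)=m_*$, the convergence at time $0$ is strong in $L^2$, and $v$ has infinite $S$ norm on both half-lines.

For any times $t_n$, the sequence $v(t_n+\cdot)$ again satisfies \eqref{ps}. Therefore the orbit of $v$ is precompact in $L^2$ modulo translations.
\end{proof}

We now derive the main results, assuming Theorem \ref{rig}.

\begin{proof}[{\bf Proof of Theorem \ref{res}}]
Let $J$ be the largest integer for which there are $t_n\to\infty$ and pairwise diverging $x_n^1,\dots,x_n^J$ such that each $u(t_n+\cdot,x_n^j+\cdot)$ converges to a solitary wave $v^j$. Theorems \ref{red} and \ref{rig} give $J\ge1$. A largest $J$ exists because the masses of these waves are bounded below, by Lemma \ref{loc}(2).

Pass to a subsequence and add further pairwise diverging centers $x_n^j$, $j>J$, with limits $v^j$, so that any sequence diverging from all the centers gives the limit zero. Then $\sum_jM(v^j)\le M(u)$. For each fixed $s$,
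\begin{equation}\label{ex}
\limsup_{n\to\infty}\Big\|u(t_n+s)-\sum_{j\le J}v^j(s,\cdot-x_n^j)\Big\|_{L^\infty}\le\sup_{j>J}\|v^j(s)\|_{L^\infty}.
\end{equation}

Each $v^j$ with $j>J$ scatters forward. Otherwise its translates would converge to a solitary wave along some times $s_k\to\infty$, and a diagonal sequence $t_{n_k}+s_k$ would carry $J+1$ solitary waves. Since also $\|v^j\|_{L^\infty}^4\lesssim M(v^j)$, the right side of \eqref{ex} tends to zero as $s\to\infty$. A diagonal choice of $s$ and $n$ finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Choose $\lambda_0$ as in Lemma \ref{gs}. In the situation of Theorem \ref{res}, we have $\int F(u(t_n))\to\sum_j\int F(Q_j)$. Weak lower semicontinuity then gives $A_c(u_0)\ge\sum_jA_c(Q_j)\ge d(c)$. So a solution with $A_c(u_0)<d(c)$ which is bounded for $t\ge0$ scatters forward.

Suppose that $H_-\le u(t)\le H_+$. Then $W_c(u)\ge0$, and
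\begin{equation}\label{bog}
A_c(u)=\int\tfrac12u_x^2+W_c(u)\,dx\ge\int|u_x|\sqrt{2W_c(u)}\,dx .
\end{equation}
If $u(t)$ takes the value $H_+$ or $H_-$, the right side is at least $d(c)$ by \eqref{act}. Hence the condition $H_-<u(t)<H_+$ holds either at all times or at none.

In the first case $\|u_x\|_{L^2}^2\le2d(c)$, so $u$ is global and scatters. In the second case $u$ cannot scatter, since scattering implies $\|u(t)\|_{L^\infty}\to0$. It is therefore unbounded. Negative times follow from the symmetry $u(t,x)\mapsto u(-t,-x)$.

Finally, let $u_0\ne0$ and $E(u_0)\le0$. For small $c$, Lemma \ref{gs} gives $A_c(u_0)\le\frac c2M(u_0)<d(c)$. The first case would imply $\|\partial_xu_0\|_{L^2}^2\le cM(u_0)$, which fails for small $c$.
\end{proof}

\section{Regularity of an almost periodic solution}\label{s:reg}

In this section $\|u(t)\|_{H^1}\le R$. Constants may depend on $R$, on $\|f\|_{C^5[-C_0R,C_0R]}$ and on an upper bound for the speeds $\nu$ below. Any other dependence on $f$ is stated. For an interval $I\subset(-\infty,-1]$ and $\nu\geq1$, define the cone
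\[
\Gamma_\nu=\{(t,x):t\in I,\ x\ge\nu|t|\}.
\]

\subsection{Duhamel's formula on a cone}
Let $1\le\nu'<\nu$ with $\sigma=\nu-\nu'\le1$. Let $P$ be a smooth even multiplier, decreasing in $|\xi|$, with symbol $1$ for $3\xi^2\le\nu'+\sigma/3$ and $0$ for $3\xi^2\ge\nu'+2\sigma/3$. Let $\chi$ be a smooth function of $x-\nu'|t|$ which increases from $0$ to $1$ on $[0,\sigma/10]$. Both can be chosen with $j$th derivatives $O(\sigma^{-j})$.

Take $(t,x)\in\Gamma_\nu$ and $(s,y)\in\operatorname{supp}(1-\chi)$ with $s\in I$, and put $D=|t|+|s|+|x|+|y|$. The kernel of $e^{-(t-s)\partial_x^3}$ has phase $\Phi=(x-y)\xi+(t-s)\xi^3$. Suppose that either $s\ge t$ and $\xi$ lies in the support of $P$, or $s\le t$ and $\xi$ lies in the support of $1-P$. In both cases
\[
\partial_\xi\Phi\ge(x-\nu|t|)+(\nu'|s|-y)+\tfrac\sigma3(|t|+|s|)\gtrsim\sigma D .
\]
In the second case we also have $\partial_\xi\Phi\gtrsim\sigma|t-s|\xi^2$. By repeated integration by parts, the two projected kernels and any fixed number of their $x$ derivatives are
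\begin{equation}\label{ker}
O(\sigma^{-C}D^{-10}).
\end{equation}

On $I=[t_1,t_2]$, we write $Pu$ by Duhamel's formula from $t_2$, and $(1-P)u$ by Duhamel's formula from $t_1$. We split the data and the nonlinearity using $\chi$. Then \eqref{lin} and \eqref{ker} give, with an absolute constant $C_1$,
\begin{equation}\label{cone}
\|u\|_{S(\Gamma_\nu)}\le C_1\big(\|u\|_{L^\infty_tL^2_x(\Gamma_{\nu'})}+\|f(u)\|_{Y(\Gamma_{\nu'})}\big)+C\sigma^{-C}|t_2|^{-1}.
\end{equation}

\begin{lemma}\label{small}
Let $\eta$ be small in terms of $\|f\|_{C^5[-1,1]}$, and let $I=(-\infty,-T]$. Suppose that $|u|\le1$ on $\Gamma_\nu$ and $\|u\|_{L^\infty_tL^2_x(\Gamma_\nu)}\le\eta/(6C_1)$. If $T$ is larger than a constant depending also on $\eta$, then $\|u\|_{S(\Gamma_{\nu+1})}\le\eta$.
\end{lemma}

\begin{proof}
Restrict time to $[-T',-T]$ and put $\nu_n=\nu+1/n$. Let $N_n$ be the least number of intervals in a partition such that the $S(\Gamma_{\nu_n})$ norm is at most $\eta$ on each interval. By Lemma \ref{loc}, $N_n$ is bounded in $n$ for fixed $T'$.

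Take an optimal partition for $\nu_{n+1}$. By \eqref{cone}, the part of each interval where $|t|\ge C_2n^{C_2}$ has $S(\Gamma_{\nu_n})$ norm at most $\eta/2$. We merge these parts in pairs, and cover the remaining times using Lemma \ref{loc}. This gives
\[
N_n-1\le\tfrac12(N_{n+1}-1)+b_n,
\]
where $b_n\lesssim n^{C_2}$, and $b_n=0$ if $C_2n^{C_2}\le T$. Hence $N_1-1\le\sum2^{1-n}b_n<1$ for large $T$. Now let $T'\to\infty$.
\end{proof}

\subsection{Higher derivatives}

\begin{lemma}\label{high}
Suppose that $|u|\le\kappa$ on $\Gamma_\nu$ and $\|u\|_{S(\Gamma_\nu)}\le\eta$, where $\eta$ is small in terms of $\|f\|_{C^5[-\kappa,\kappa]}$. Assume one of the following:
\begin{enumerate}
\item $I=[t_1,t_2]$ and $\|u(t_1)\|_{H^k(x\ge\nu|t_1|)}\le B$;
\item $I=(-\infty,t_2]$ and $\|u(t)\|_{L^2(x\ge\nu|t|)}\to0$ as $t\to-\infty$.
\end{enumerate}
Then $\|u(t)\|_{H^k(x\ge(\nu+1)|t|)}\le C$ for $t\in I$, where $C$ depends also on $k$, $B$ and $\|f\|_{C^{k+5}[-\kappa,\kappa]}$.
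\end{lemma}

\begin{proof}
We show by induction on $j\le k$ that $u,\dots,\partial_x^ju$ are bounded in $X(\Gamma_{\nu+j/k})$. This holds for $j=0$. Assume it for some $j<k$. Let $D_h$ be the forward difference quotient in $x$, with $0<h<1$, and set
\[
w=D_h\partial_x^ju,\qquad \nu_n=\nu+\frac jk+\frac1{kn},\qquad a_n=\|w\|_{X(\Gamma_{\nu_n})}.
\]
For fixed $h$ the sequence $a_n$ is bounded.

Take $P$ and $\chi$ for the pair $\nu_{n+1}<\nu_n$. By the bound on $u$ and \eqref{ker}, the $X(\Gamma_{\nu_n})$ norm of $Pw$ is $O(n^C)$. For $(1-P)w$ we use Duhamel's formula from $t_1$. In the terms containing $1-\chi$ we put all derivatives on the kernel, and these terms are $O(n^C)$ by \eqref{ker}. The term containing $\chi u(t_1)$ is $O(n^C)$ in case (1). In case (2) it tends to zero in distributions as $t_1\to-\infty$.

For the last term, the Leibniz rule gives
\[
\|D_h\partial_x^j(\chi f(u))\|_Y\le16\|f\|_{C^5[-\kappa,\kappa]}\eta^4a_{n+1}+Cn^C .
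\]
Indeed, the first term bounds the part containing $w$. Up to translations and derivatives of $\chi$, the other parts are products $f^{(i)}(u)\partial_x^{j_1}u\cdots\partial_x^{j_i}u$, with $1\le j_l\le j$ and $\sum j_l\le j+1$. If $i\le5$, we use $|f^{(i)}(u)|\lesssim|u|^{5-i}$ and put five factors in $S$. If $i>5$, then every $j_l<j$, so the extra factors are bounded by Sobolev embedding.

Thus $a_n\le\frac12a_{n+1}+Cn^C$. Iterating bounds $a_1$ uniformly in $h$, and we let $h\to0$.
\end{proof}

\begin{corollary}\label{prop}
Let $\tau$ be sufficiently small, and suppose that $\|u(-\tau)\|_{H^k(x\ge L)}\le B$. Then for every $L'$,
\[
\|u(t)\|_{H^k(x\ge-L')}\le C,\qquad |t|\le\tau/2 .
\]
The constant depends also on $\tau,k,B,L,L'$ and $\|f\|_{C^{k+5}[-R,R]}$.
\end{corollary}

\begin{proof}
By Lemma \ref{loc}, the $S$ norm on $[-\tau,\tau]$ is small. Translate this interval to $I=[-1-2\tau,-1]$, and the point $L$ to $\nu(1+2\tau)$. For $|t|\le1+3\tau/2$, the edge of $\Gamma_{\nu+1}$ lies at least $\nu\tau/2-2$ to the left of that point. Apply Lemma \ref{high} with $\nu$ large.
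\end{proof}

Let $\delta_0(R)\le1$ be a small constant, fixed in the next proof. We say that an almost periodic solution has \emph{type} $(R,\delta,L)$ if $0<\delta\le\delta_0(R)$ and, for all $t$,
\[
\|f\|_{C^5[-1,1]},\ \|u(t)\|_{H^1},\ |\dot x(t)|\le R,\qquad \|u(t)\|_{(L^2\cap L^\infty)(|x-x(t)|\ge L)}\le\delta .
\]
Every nonzero almost periodic solution has a type. One chooses first $R$, then any sufficiently small $\delta$, and then $L$.

\begin{proposition}\label{reg}
If $u$ has type $(R,\delta,L)$, there is a constant $L_1\ge L$ such that, for every $k$,
\begin{equation}\label{tail}
\sup_t\|u(t)\|_{H^k(|x-x(t)|\ge L_1)}\le C_k .
\end{equation}
Here $C_k$ depends on the higher derivatives of $f$ only through $\|f\|_{C^{k+5}[-\delta,\delta]}$. Moreover, $\sup_t\|u(t)\|_{H^k(\R)}$ is bounded in terms of the type and $\|f\|_{C^{k+5}[-C_0R,C_0R]}$.
\end{proposition}

\begin{proof}
Choose $\eta=\eta(R)$ to satisfy Lemma \ref{small}, and Lemma \ref{high} for $\kappa\le1$. Let $\delta_0=\min(1,\eta/(6C_1))$ and $\nu=R+1$, and take $T$ from Lemma \ref{small}. Translate a given time to $-T$, and translate in space so that $x(-T)+L=RT$. Then $x(t)+L\le R|t|$ for $t\le-T$.

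Lemma \ref{small} now applies on $\Gamma_{R+1}$. The distance from $x(t)$ to this cone tends to infinity, so the mass in the cone tends to zero by precompactness. Lemma \ref{high}(2), with $\nu=R+2$ and $\kappa=\delta$, gives \eqref{tail} on the right with $L_1=L+3T$. The estimate on the left follows by considering $u(-t,-x)$. Corollary \ref{prop} then covers the region in between.
\end{proof}

\section{Radiation from a moving extremum}\label{s:rad}

At a point where $u_x=0$, the equation reads $u_t=-u_{xxx}$. So the next result says that nonzero, nondegenerate extreme values are constant in time.

\begin{theorem}\label{frozen}
There is a dense $G_\delta$ set $\mathscr G\subset\mathscr S$ with the following property. If $\theta\in\mathscr G$, $p\ge5$ and $\lambda\ne0$, then every almost periodic solution satisfies
\begin{equation}\label{P}
u\,u_{xx}\,u_{xxx}=0\qquad\text{wherever }u_x=0 .
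\end{equation}
\end{theorem}

\begin{proof}
Fix integers $p,R,L$ and a rational $\delta\le\delta_0(R)$. Let $\mathscr B$ be the set of $\theta$ such that, for some $1/R\le|\lambda|\le R$, a solution of type $(R,\delta,L)$ has a point where
\begin{equation}\label{event}
u_x=0,\qquad|u|\ge3\delta,\qquad|u_{xx}|\ge\delta,\qquad|u_{xxx}|\ge\delta .
\end{equation}
Any failure of \eqref{P} puts $\theta$ in one of these countably many sets. By Baire's theorem, it is enough to show that $\mathscr B$ is nowhere dense.

\medskip
{\bf Step 1.} (The perturbation)
Fix $\theta_0\in\mathscr S$ and an integer $K\ge30$, and put $k=3K+100$. Let $G$ be a real even Schwartz function such that $\int G(y)e^{i\sigma y}dy$ equals $1$ for $|\sigma|\le1$ and vanishes for $|\sigma|\ge2$. Let $\zeta\in C_c^\infty$ vanish on $[-\delta,\delta]$ and equal $1$ for $2\delta\le|y|\le2R$. Let $\mathcal H$ be a finite set of levels, to be chosen in Step 2.

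For large $N$, put $\ep=N^{-K}$ and consider the functions
\begin{equation}\label{pert}
\theta(y)=\theta_0(y)+\ep\,\zeta(y)\sum_{h\in\mathcal H}G(N(y-h))+\rho(y),\qquad \rho\in\mathscr S,\quad\|\rho\|_{C^{k+5}}<\ep^2 .
\end{equation}
They form an open set. The middle term has fixed compact support and tends to zero in $C^{K-1}$ as $N\to\infty$, and $K$ is arbitrary. So it suffices to show that, for large $N$, no function \eqref{pert} lies in $\mathscr B$.

Suppose that one does, and let $u$ be a corresponding solution. Translate so that \eqref{event} occurs at time $0$ and $x(0)=0$. Let $f_0$ be the nonlinearity given by $\theta_0$. Then
\[
f=f_0+g+\lambda y^p\rho,\qquad g(y)=\ep\lambda y^p\zeta(y)\sum_{h\in\mathcal H}G(N(y-h)).
\]
All constants below are independent of $N$, $\rho$, $\lambda$ and $u$.

\medskip
{\bf Step 2.} (A smooth comparison solution)
Since $g=0$ on $[-\delta,\delta]$, the bound \eqref{tail} holds uniformly in $N$. Since $f$ is locally bounded in $C^{25}$, $u$ is also uniformly bounded in $H^{20}(\R)$.

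Fix a small $\tau\le1$. Let $w$ solve \eqref{eq} on $[-\tau,\tau]$ with nonlinearity $f_0$ and $w(-\tau)=u(-\tau)$. Put $L_2=L_1+R+1$. Corollary \ref{prop}, applied to $w$, gives
\begin{equation}\label{w}
\|w(t)\|_{H^k(x\ge-L_2-2)}\lesssim1,\qquad|t|\le\tau/2 .
\end{equation}
The equation gives corresponding bounds for the time derivatives of $w$. We have $|f-f_0|\lesssim\ep|y|^5$ on bounded sets. So by \eqref{lin} and \eqref{nl}, the difference $r=u-w$ satisfies
\begin{equation}\label{r}
\|r\|_{X([-\tau,\tau])}\lesssim\ep .
\end{equation}

By interpolation, $r(0)=o(1)$ in $C^3([-L_2,L_2])$. By \eqref{event} and the implicit function theorem, there is a curve, defined for $|t|\le\tau_1\le\tau/4$, on which
\[
w_x=0,\qquad|w|\ge2\delta,\qquad|w_{xx}|\ge\delta/2,\qquad|w_t|\ge\delta/2 .
\]
The number $\tau_1$ depends only on $\delta$ and the bounds \eqref{w}. For large $N$ these bounds do not depend on $\mathcal H$.

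Along the curve, $w$ sweeps out an interval of length at least $\delta\tau_1$. We therefore choose $\mathcal H=\frac12\delta\tau_1\mathbb Z\cap[-2R,2R]$. Then $w(t_1,x_1)=h_1\in\mathcal H$ at some point $(t_1,x_1)$ of the curve.

\medskip
{\bf Step 3.} (The tails allow no radiation)
By Taylor's formula and \eqref{r},
\[
r_t+r_{xxx}+(Vr)_x=-\partial_x\big(g(w)+\mathcal E\big),\qquad V=f_0'(w),
\]
where $\mathcal E=O(N\ep^2)$ in $L^1$ on bounded sets. We test this equation against an approximate solution of the adjoint equation.

Put $\Xi=N^{1/3}$ and $\xi=\Xi s$, where $\delta/4\le s^3\le\delta/2$. Let $a_0(t)$ be a cutoff to $|t|<\tau/2$ which equals $1$ on $|t|\le\tau/4$. Set $a_{-1}=0$, and define $a_1,\dots,a_7$ by
\[
3\partial_xa_j=i(3\partial_x^2+V)a_{j-1}+(\partial_t+\partial_x^3+V\partial_x)a_{j-2},\qquad a_j(t,0)=0 .
\]
Let $\omega(x)$ be a cutoff to $|x|<L_2+1$ which equals $1$ on $|x|\le L_2$, and let
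\[
\psi=\omega\,e^{i\Phi}\sum_{j=0}^7\xi^{-j}a_j,\qquad\Phi=\xi(x-x_1)+\xi^3(t-t_1).
\]

Then $\psi_t+\psi_{xxx}+V\psi_x$ is $O(\xi^{-6})$, apart from terms containing derivatives of $\omega$. On the support of those terms $r$ is bounded in $H^k$, by \eqref{tail} and \eqref{w}. After $3K+8$ integrations by parts in $x$, their pairing with $r$ is $O(\ep N^{-2})$. Using \eqref{r} for the remaining terms, we obtain
\begin{equation}\label{upper}
\mathcal I(s):=\ep^{-1}\iint g(w)\,\frac{\psi_x}{i\xi}\,dx\,dt=O(N^{-2}).
\end{equation}

\medskip
{\bf Step 4.} (The extremum radiates)
Translate $(t_1,x_1)$ to the origin. We have
\[
\mathcal I(s)=\sum_{h\in\mathcal H}\iint G(N(w-h))\,e^{i(\Xi sx+Ns^3t)}\,b(t,x,s)\,dx\,dt .
\]
The amplitude $b$ has bounded support and bounded derivatives of all the orders used below. Also $b(0,0,s)=\lambda h_1^p+O(\Xi^{-1})$.

Write $G$ as a Fourier integral over $|\sigma|\le2$. Where $|w_t|\le\delta/16$ we have $|\sigma w_t+s^3|\ge\delta/8$. Integration by parts in $t$ shows that this region contributes $O(N^{-2})$.

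Cover the remaining region by a bounded number of small patches, on each of which $|w_t|\ge\delta/32$ and $(w,x)$ are coordinates. Take a partition of unity in which one function equals $1$ near the origin. Consider one patch and one level $h$. If $h$ is not a value of $w$ on the patch, the contribution is negligible. Otherwise write the level set $w=h$ as $t=\gamma(x)$, and substitute $w=h+y/N$. The contribution becomes
\begin{equation}\label{piece}
N^{-1}\int e^{i(\Xi sx+Ns^3\gamma(x))}\,\tilde b(x,s)\,dx ,
\end{equation}
where $\tilde b$ has bounded derivatives because $G$ is a Schwartz function.

For the level $h_1$ in the patch at the origin, $\gamma(0)=\gamma'(0)=0$ and $|\gamma''|\gtrsim1$. Since $s^3\le|w_t(0,0)|$, the choice of $G$ gives
\[
\tilde b(0,s)=\frac{\lambda h_1^p}{|w_t(0,0)|}+o(1).
\]
The phase in \eqref{piece} has one critical point. It lies at $x=O(N^{-2/3})$, and the critical value is $O(N^{-1/3})$. By stationary phase, this term equals
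\begin{equation}\label{lead}
N^{-3/2}\big(c_*s^{-3/2}+o(1)\big),
\end{equation}
where $c_*$ does not depend on $s$ and $|c_*|\gtrsim1$.

\medskip
{\bf Step 5.} (The other terms cannot cancel it)
In every other term \eqref{piece}, we have $|x|+|\gamma(x)|\gtrsim1$ on the support, up to a negligible error. Differentiating $w(\gamma(x),x)=h$ three times and using the equation gives
\[
\gamma'''=1+O(|\gamma'|+|\gamma''|).
\]
Hence $|\gamma'|+|\gamma''|+|\gamma'''|\gtrsim1$. So the set where $|\gamma'|\le2\Xi^{-7/5}$ consists of boundedly many intervals of length $O(\Xi^{-7/10})$. We call these intervals exceptional, and split \eqref{piece} with a smooth cutoff in $\Xi^{7/5}\gamma'$.

Where $|\gamma'|\ge\Xi^{-7/5}$, the $x$ derivative of the phase has size at least $c\,\Xi^3|\gamma'|$. Each integration by parts in $x$ gains $\Xi^{-3}\Xi^{14/5}=\Xi^{-1/5}$. After ten of them, this part is $o(N^{-3/2})$.

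On an exceptional interval, $x$ and $T=\Xi^2\gamma(x)$ vary by $O(\Xi^{-1/10})$, and $|x|+|T|\gtrsim1$. The $s$ derivative of the phase is $\Xi(x+3s^2T)$. It has size at least $c\,\Xi(|x|+|T|)$, provided that $s$ stays a fixed distance from one value attached to the interval.

There are boundedly many such values. So we can choose a bump function $\phi(s)\ge0$, with integral $1$ and bounded derivatives, whose support stays a fixed distance from all of them. Multiply by $\phi$ and integrate by parts twice in $s$. The exceptional intervals then contribute $O(N^{-1}\Xi^{-2})=o(N^{-3/2})$.

Together with \eqref{lead}, this gives $|\int\phi(s)\mathcal I(s)\,ds|\gtrsim N^{-3/2}$. For large $N$ this contradicts \eqref{upper}.
\end{proof}

\section{Virial identities}\label{s:vir}

It remains to show that a nonzero almost periodic solution satisfying \eqref{P} is a solitary wave. This part of the argument does not use genericity.

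\begin{proof}[{\bf Proof of Theorem \ref{rig}}]
By Proposition \ref{reg}, $u$ is smooth with bounded derivatives, and its orbit is precompact modulo translations in every $H^k$.

\medskip
{\bf Step 1.} (Intervals of monotonicity persist)
Call $h\ne0$ \emph{regular} if it is a regular value of $u:\R^2\to\R$. By Sard's theorem, almost every $h$ is regular.

Suppose that $u_x=0$ at a point of a regular level set. Then $u_{xxx}=-u_t\ne0$ there, and so $u_{xx}=0$ by \eqref{P}. Near this point the level set is a curve $t=\gamma(x)$, with $\gamma'=\gamma''=0$ and $\gamma'''=1$ at the point. Thus $\gamma$ is locally strictly increasing. It follows that a regular level set is everywhere locally a continuous graph over the $t$ axis, and that $u(t)$ is strictly monotone across it.

The level set is closed and stays within a bounded distance of $x(t)$. It is therefore a finite union of disjoint graphs $x=Z(t)$, $t\in\R$. Graphs belonging to different levels do not meet, so their order does not change with time. By the intermediate value theorem, this has two consequences.
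\begin{enumerate}
\item The numbers $\sup_xu(t,x)$ and $\inf_xu(t,x)$ are constant.
\item If $u(t)$ is monotone between two such graphs at one time, then it is so at all times.
\end{enumerate}

Fix one graph $Z$. Let $J(t)$ be the maximal interval containing $Z(t)$ on which $u(t)$ is monotone. By (2), the interior $(a,b)$ of $u(t,J(t))$ does not depend on $t$. For $h\in(a,b)$, define
\[
y(t,h)=\tfrac12u_x^2+F(u)\qquad\text{at a point of }J(t)\text{ where }u=h .
\]
Then $y_h=u_{xx}+f(u)=\mu$ is bounded. Since $u_x$ tends to zero at both ends of $J(t)$,
\begin{equation}\label{ends}
y(t,a+)=F(a),\qquad y(t,b-)=F(b)\qquad\text{for all }t .
\end{equation}

\medskip
{\bf Step 2.} (Three identities)
Suppose that $u$ is nondecreasing on $J(t)$. Let $\alpha\in C_c^\infty(a,b)$ and $\alpha_0=\int\alpha$. Define $\Psi(t,x)=\int_a^{u(t,x)}\alpha$ on $J(t)$, and extend it by constants on each side. Then $\Psi$ is smooth. On $J(t)$ it satisfies $\Psi_x=\alpha(u)u_x$ and $\Psi_t=-\alpha(u)\mu_x$.

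Use \eqref{cl}, integrate by parts, and substitute $h=u$. This gives
\begin{align}
\frac d{dt}\int\big(\Psi-\alpha_01_{x>x(t)}\big)\,dx&=\int\alpha'y_h\,dh+\alpha_0\dot x(t),\label{v1}\\
\frac d{dt}\int\Psi u^2\,dx&=\int2\alpha\,(hy_h-y)+(h^2\alpha)'y_h\,dh,\label{v2}\\
\frac d{dt}\int\Psi e\,dx&=\frac12\int\alpha''y^2-3\alpha y_h^2\,dh .\label{v3}
\end{align}
The three functionals on the left are bounded in time, because $\Psi_x$ is supported within a bounded distance of $x(t)$. If $u$ is nonincreasing on $J(t)$, we use $1_{x<x(t)}$ instead. All three right sides then change sign, which does not affect what follows.

\medskip
{\bf Step 3.} (Time averages)
Fix $T_n\to\infty$ such that $x(T_n)/T_n$ has a limit $c$. This choice does not depend on the graph $Z$. The functions $y(t,\cdot)$ are uniformly Lipschitz. So along a subsequence, the averages of $y$ and $y^2$ over $[0,T_n]$ converge uniformly, to $\bar y$ and $\overline{y^2}$.

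By \eqref{v1}, $\bar y''=c$. By \eqref{v2}, $2h\bar y'-2\bar y=ch^2$. Hence
\[
\bar y=\tfrac c2h^2+\beta h
\]
for a constant $\beta$. Next take $\alpha\ge0$ in \eqref{v3}. Jensen's inequality and weak lower semicontinuity give $(\overline{y^2})''\ge3(\bar y')^2$ in distributions. The variance $\mathcal V=\overline{y^2}-\bar y^2$ therefore satisfies
\[
\mathcal V''\ge(\bar y')^2-2\bar y\,\bar y''=\beta^2 .
\]
So $\mathcal V$ is convex and nonnegative. By \eqref{ends} it vanishes at $a$ and $b$. Thus $\mathcal V=0$ and $\beta=0$.

This conclusion does not depend on the subsequence. So for every graph $Z$ of every regular level,
\begin{equation}\label{avg}
\frac1{T_n}\int_0^{T_n}\big(\tfrac12u_x^2-W_c(u)\big)^2(t,Z(t))\,dt\to0 .
\end{equation}

\medskip
{\bf Step 4.} (Identification of the solution)
Take a countable dense set of regular levels. By \eqref{avg}, there are times $t_n$ along which $\frac12u_x^2-W_c(u)\to0$ on each graph of each of these levels. We may assume that $u(t_n,\cdot+x(t_n))\to Q\ne0$ in $H^3$. Then $\frac12(Q')^2=W_c(Q)$ on a dense subset of $\{Q'\ne0\}$.

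Differentiating, we find that $Q''+f(Q)=cQ$ on the closure of $\{Q'\neq0\}$. On each complementary interval $Q$ is constant, and the equation extends to it from an endpoint. So $Q$ is a solitary wave profile. Suppose that it is positive, with maximum $H$; the negative case is the same.

By (1) of Step 1, $0\le u(t)\le H$ and $\max u(t)=H$ for every $t$. By the conservation laws, $A_c(u(t))=A_c(Q)$. In view of \eqref{act}, equality must then hold in \eqref{bog}, so $\frac12u_x^2=W_c(u)$ everywhere. As above, this implies $u_{xx}+f(u)=cu$. Therefore $u_t=-cu_x$, and $u$ is a solitary wave.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Do} B. Dodson, Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation, \emph{Ann. PDE} 3 (2017).

\bibitem{DG} B. Dodson and C. Gavrus, Instability of the soliton for the focusing, mass-critical generalized KdV equation, \emph{Discrete Contin. Dyn. Syst.} 42 (2022).

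\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, Profiles for bounded solutions of dispersive equations, with applications to energy-critical wave and Schr\"odinger equations, \emph{Commun. Pure Appl. Anal.} 14 (2015).

\bibitem{FLP} L. G. Farah, F. Linares and A. Pastor, The supercritical generalized KdV equation: global well-posedness in the energy space and below, \emph{Math. Res. Lett.} 18 (2011).

\bibitem{FLPV} L. G. Farah, F. Linares, A. Pastor and N. Visciglia, Large data scattering for the defocusing supercritical generalized KdV equation, \emph{Comm. Partial Differential Equations} 43 (2018).

\bibitem{GGSZ} O. Gomide, M. Guardia, T. Seara and C. Zeng, On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting, \emph{Invent. Math.} (2025).

\bibitem{HR} J. Holmer and S. Roudenko, A sharp condition for scattering of the radial 3D cubic nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 282 (2008).

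\bibitem{ILP} P. Isaza, F. Linares and G. Ponce, On the propagation of regularity and decay of solutions to the $k$-generalized Korteweg--de Vries equation, \emph{Comm. Partial Differential Equations} 40 (2015).

\bibitem{KM} C. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, \emph{Invent. Math.} 166 (2006).

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{Ko} H. Koch, Self-similar solutions to super-critical gKdV, \emph{Nonlinearity} 28 (2015).

\bibitem{La} Y. Lan, Stable self-similar blow-up dynamics for slightly $L^2$-supercritical generalized KdV equations, \emph{Comm. Math. Phys.} 345 (2016).

\bibitem{MM} Y. Martel and F. Merle, A Liouville theorem for the critical generalized Korteweg--de Vries equation, \emph{J. Math. Pures Appl.} 79 (2000).

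\bibitem{Me} F. Merle, Existence of blow-up solutions in the energy space for the critical generalized KdV equation, \emph{J. Amer. Math. Soc.} 14 (2001).

\bibitem{Si} I. M. Sigal, Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, \emph{Comm. Math. Phys.} 153 (1993).

\bibitem{Ta} T. Tao, Two remarks on the generalised Korteweg--de Vries equation, \emph{Discrete Contin. Dyn. Syst.} 18 (2007).

\bibitem{ZLL} L. Zhang, B. Liu and X. Li, Dynamics at and below the ground-state mass for the focusing mass-critical gKdV equation, arXiv:2612.38846.

\bibitem{A1} Scattering and soliton resolution for the $L^2$-critical gKdV equation below and near the ground-state mass, preprint, arXiv:2612.48745.

\bibitem{A2} Scattering for the focusing generalized Korteweg--de Vries equation, preprint, arXiv:2612.35198.

\end{thebibliography}

\end{document}
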